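\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\widetilde O}
\newcommand{\down}[1]{\lfloor #1\rfloor}
\newcommand{\PP}{\mathcal P}
\newcommand{\AAA}{\mathcal A}
\newcommand{\QQ}{\mathcal Q}

\title{$L_\infty$ Hausdorff Distance Under Translation in $O(n^{d-\eps})$ Time:\\
A Faster Algorithm for Klee's Measure Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
For every constant $d\ge3$, we compute the minimum directed $L_\infty$ Hausdorff
distance under translation between two sets of $n$ points in $\R^d$ in
$O(n^{d-\eps})$ time, for some $\eps>0$ depending on $d$. This is a polynomial
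improvement over the bound near $n^d$ of Chan [SoCG'23]. It rests on an
$O(N^{d/2-\eps})$-time algorithm for Klee's measure problem on $N$ boxes, whose
exponent had stood at $d/2$ since the work of Overmars and Yap. Both algorithms are
deterministic and use fast matrix multiplication.

For sets of unequal sizes $n$ and $m$, we obtain $O((mn)^{d/2-\eps})$ expected time
when $d$ is odd, and time near $m^{d/2}n^{d/2-\eps}$ when $d$ is even. In the even
case, the exponent of $m$ is optimal under the $k$-Orthogonal Vectors Hypothesis.
\end{abstract}

\section{Introduction}\label{sec:intro}

We revisit a classical question in geometric pattern matching.

\begin{problem}\label{p:haus}
\emph{($L_\infty$ Translational Hausdorff)}\ \
For $P,Q\subset\R^d$ with $|P|=n$ and $|Q|=m$, find
$\min_{v\in\R^d}\max_{p\in P}\min_{q\in Q}\|p+v-q\|_\infty$.
\end{problem}

The problem goes back to Huttenlocher and Kedem~\cite{HK}. Chew and Kedem~\cite{CK}
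solved it in $\OO(mn)$ time in the plane.\footnote{The notation $\OO$ hides
polylogarithmic factors. The dimension is a constant, all boxes and orthants are
axis-parallel, and logarithms are binary. We use the real RAM, with the usual
operations on $O(\log N)$-bit indices.} For $m=n$, Chew, Dor, Efrat, and
Kedem~\cite{CDEK} obtained $\OO(n^3)$ time for $d=3$ and $\OO(n^{5d/4})$ time for
large $d$. Chan~\cite{Chan23} then achieved $\OO((mn)^{d/2})$ for all $d\ge4$, and
showed that this is conditionally optimal for \emph{combinatorial} algorithms when
$m\le n$. The only later improvement we know of is due to Angrick, Buchin, Gokaj, and
K\"unnemann~\cite{ABGK}, who reached almost linear time for $d=3$ and $n=m^{o(1)}$.
They suggested that their bound might extend to $\OO(n^{d+1}m^{\down{d/2}})$ in
general, and left the other regimes open.

We improve Chan's bound by a polynomial factor in every dimension $d\ge3$, including
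in the main case $m=n$. We also prove the bound suggested by Angrick et al. See
Table~\ref{tbl}. The saving $\eps$ is positive but very small, and we make no attempt
to optimize it.

\begin{table}[ht]
\centering
\begin{tabular}{l|ll}
 & previous bound & new bound\\\hline
Problem~\ref{p:haus}, $m=n$ & $n^d$ \cite{CDEK,Chan23} & $n^{d-\eps}$\rule{0pt}{1.2em}\\
Problem~\ref{p:haus}, $d$ odd & $(mn)^{d/2}$ \cite{CDEK,Chan23} & $(mn)^{d/2-\eps}$ (expected)\\
Problem~\ref{p:haus}, $d$ even & $(mn)^{d/2}$ \cite{Chan23} & $m^{d/2}n^{d/2-\eps}$\\
Problem~\ref{p:haus}, $d\ge5$ odd, $n=m^{o(1)}$ & $m^{d/2+o(1)}$ \cite{Chan23}
   & $m^{\down{d/2}+o(1)}$ (expected)\\
Problem~\ref{p:klee} & $N^{d/2}$ \cite{OY,Chan13} & $N^{d/2-\eps}$
\end{tabular}
\caption{Running times for $d\ge3$, up to polylogarithmic factors. Here $\eps>0$
depends only on $d$.}\label{tbl}
\end{table}

\paragraph{Connection to Klee's measure problem.}
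Most of our work concerns the first of the next two problems.

\begin{problem}\label{p:klee}
\emph{(Klee's Measure Problem)}\ \ Find the volume of the union of $N$ boxes in $\R^d$.
\end{problem}

\begin{problem}\label{p:col}
\emph{(Colored Orthants)}\ \ We are given a box $\Gamma$ and $N$ colored closed
orthants in $\R^d$. Let $S_\chi$ be the union of the orthants of color $\chi$. Test
whether $\Gamma\cap\bigcap_\chi S_\chi$ is empty, or find its volume.
\end{problem}

A translation $v$ achieves distance at most $\Delta$ iff, for each $p\in P$, it lies in
one of the $m$ hypercubes $q-p+[-\Delta,\Delta]^d$. Give these hypercubes color $p$.
Within a cell of a grid of side $2\Delta$, they look like orthants. Thus the decision
version of Problem~\ref{p:haus} splits into instances of Problem~\ref{p:col} in which
each of the $n$ colors has $O(m)$ orthants in total. Optimization costs a further
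logarithmic factor~\cite{FJ}. See \cite[Section~1]{Chan23} for both reductions.

Overmars and Yap~\cite{OY} solved Problem~\ref{p:klee} in $O(N^{d/2}\log N)$ time, and
Chan~\cite{Chan10,Chan13} removed the logarithm for $d\ge3$. His Hausdorff algorithm
extends this exponent to Problem~\ref{p:col}. We solve Problem~\ref{p:klee} in
$O(N^{d/2-\eps})$ time (Theorem~\ref{thm:klee}), and then reduce
Problem~\ref{p:col} to many small instances of Problem~\ref{p:klee}.

\paragraph{Conditional lower bounds.}
Until recently, such an improvement looked unlikely, at least in three dimensions.
K\"unnemann~\cite{Kun} proved an $N^{3/2-o(1)}$ lower bound for Problem~\ref{p:klee}
with $d=3$ under the Hyperclique Hypothesis. The same hypothesis gave lower bounds in
higher dimensions~\cite{GK} and for Problem~\ref{p:haus}~\cite{ABGK}. It has now been
refuted by Fischer~\cite{Fis}, by Alman, Li, Pant, Pratt, and Williams~\cite{ALPPW},
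and by Chan, Itakura, Ma, and Yu~\cite{CIMY}. Since the reductions go from hypercliques
to geometry, the refutations do not by themselves give geometric algorithms. One
barrier survives: Section~\ref{sec:lb} derives the $m^{\down{d/2}-o(1)}$ lower bound
of~\cite{ABGK} from the $k$-Orthogonal Vectors Hypothesis instead. Under that
hypothesis, and for $d\ge3$, an $O((mn)^{d/2-\eps})$ bound valid for all $m,n$ exists
exactly when $d$ is odd.

\paragraph{Techniques.}
On a grid with about $\sqrt N$ slabs per axis, the uncovered volume essentially takes
the form $\sum_uF_1(u)\cdots F_d(u)$, where $F_i(u)$ is the uncovered length of cell $u$
along axis $i$. Unlike a factor in a hyperclique count, $F_i$ depends on every bit of
$u$. However, it has a low-rank description at every scale, and we show that this
suffices. The basic step replaces a sum of products by one product of sums, minus cross
terms. Before doing so, we permute the index bits of each summand according to an
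error-correcting code, so that every cross term is easier than the original problem.

Trading products for cross terms is the idea behind Winograd's inner product
algorithm~\cite{Win} and Pan's trilinear aggregation~\cite{Pan}. Swapping index digits
and evaluating different terms in different orders is central to Fischer's
algorithm~\cite{Fis}. Our Lemma~\ref{lem:lin} is a form of rectangular $k$-wise matrix
multiplication, which is also the subject of the recent preprint~\cite{Rect}; we claim
no priority for that lemma. The main new ingredients are Theorem~\ref{thm:sum} and the
geometric reduction to it.

\section{Summing Products of Layered Functions}\label{sec:alg}

In this section, $B$ is a finite set of \emph{positions}, $u$ ranges over $\{0,1\}^B$,
and $\OO$ hides factors polynomial in $|B|$. Functions of $u$ may have auxiliary
arguments. A \emph{table} is a real-valued function whose entries can each be obtained
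in $\OO(1)$ time. A function \emph{ignores} a (known) set $Z\subseteq B$ if it does not
depend on the bits in $Z$. Every permutation $\pi$ that we use swaps disjoint pairs of
positions. If $A(u)$ ignores $Z$, then $A(\pi u)$ ignores $\pi(Z)$. We write $[\cdot]$
for an indicator, and omit roundings that affect only constant factors.

We need two known facts.
\begin{description}
\item[Matrix multiplication \cite{LR}.] For every $\eta>0$ there is a constant $C_0$ such
that an $S^{C_0}\times S$ matrix can be multiplied by an $S\times S$ matrix in
$O(S^{C_0+1+\eta})$ time.
\item[Codes.] If $\ell\ge20b$, there are $2^b$ binary words of length $\ell$ with pairwise
Hamming distance at least $\ell/3$. Over an alphabet of size 64, the distance can be made
$3\ell/4$. The greedy Gilbert--Varshamov construction finds such codes in $2^{O(\ell)}$
time, which will always be negligible.
\end{description}

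\paragraph{Applying many linear maps at once.}
Call a function \emph{$(c,t,H)$-simple} if it is given as a sum $\sum_zP$, where the
auxiliary argument $z$ takes at most $2^{ct}$ values and $P$ is a product of at most $c$
factors. Each factor must be a table that ignores at least $H$ positions, or a comparison
$[A\le A']$ of two such tables. Different tables may ignore different positions.

\begin{lemma}\label{lem:lin}
For all constants $c\ge1$ and $0<\eta\le1$ there is a constant $C$ with the following
property. Let $x$ and $y$ range over sets of size at most $S\le2^{ct}$, let
$\phi(u,x,y)$ be $(c,t,Ct)$-simple, and let $U(u,x)$ be a table. Then all values
\[ V(u,y)=\sum_x\phi(u,x,y)\,U(u,x) \]
can be computed in $\OO(2^{|B|+\eta t}S)$ time.
\end{lemma}
\begin{proof}
Write $\phi=\sum_zP$. First suppose that there are no comparisons. We use induction on
the number of factors of $P$, for all $c$ and $\eta$ simultaneously.

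If there is one factor, fix the bits outside $Ct$ positions that it ignores. What remains
is the product of a $2^{Ct}\times S$ matrix and an $S\times S$ matrix. For large $C$,
forming the latter and multiplying take $\OO(2^{3ct}+2^{Ct}S^{1+\eta/c})$ time, which
suffices.

Otherwise write $P=AP'$, where $A$ is one factor, and let $A'$ be a factor of $P'$. Put
$b=\lceil\eta t/4\rceil$, $q=\lceil12c/\eta\rceil$, and $\ell=3C't$, where the constant
$C'$ is large enough for the inductive calls below. Note that $3ct\le qb=O(t)$. Choose a
set $K$ of $qb$ positions, and $q$ lists of $\ell$ pairs $(p,p')$, where $A$ ignores $p$
and $A'$ ignores $p'$. For large $C$, all these positions can be chosen distinct. View
$\kappa\in\{0,1\}^K$ as $q$ blocks of $b$ bits. Let $\pi_\kappa$ swap the $j$-th pair of
list $i$ iff the binary codeword of block $i$ has a 1 in place $j$.

For $u\in\{0,1\}^{B\setminus K}$, write $A_\kappa(u,\cdot)=A(\kappa,\pi_\kappa u,\cdot)$,
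and likewise for the other functions. With
$M(u,x,y,z)=\sum_{\kappa'}P'_{\kappa'}U_{\kappa'}$, we have
\begin{equation}\label{eq:lin}
V_\kappa(u,y)\ =\ \sum_{x,z}A_\kappa M\ -\
\sum_{\kappa'\ne\kappa}\ \sum_{x,z}A_\kappa P'_{\kappa'}U_{\kappa'}.
\end{equation}
Computing $M$ is an instance of the lemma with fewer factors, input index $(\kappa',x)$,
and output index $(x,y,z)$. The first term of (\ref{eq:lin}) is then an instance with one
factor, input index $(x,y,z)$, and output index $(\kappa,y)$.

For the second term, group the pairs $(\kappa,\kappa')$ by the first block in which they
differ and by their two values in that block. Fix one of these at most $q4^b$ groups. The
two codewords differ in at least $\ell/3$ places. At each such place, exactly one of
$\pi_\kappa,\pi_{\kappa'}$ swaps the pair $(p,p')$. Hence $A_\kappa$ and $A'_{\kappa'}$
ignore the same member of the pair, and this member is the same throughout the group. So
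\[ [(\kappa,\kappa')\mbox{ is in the group}]\cdot A_\kappa A'_{\kappa'} \]
is a \emph{single} table that ignores $C't$ positions. The group is therefore an instance
with fewer factors, input index $(\kappa',x)$, and output index $(\kappa,y)$.

In all these instances, the other factors still ignore $Ct-qb-2q\ell\ge C't$ positions.
There are $O(2^{\eta t/2})$ instances, each with $|B|-qb$ positions and index sets of size
at most $2^{qb}S$. Induction with $\eta/2$ gives the claimed time.

We remove comparisons by the bucketing trick of Matou\v sek~\cite{Mat}. For a factor
$[A\le A']$, choose disjoint sets of $s=Ct/2$ positions ignored by $A$ and $A'$
respectively. Fix $x,y,z$ and all other bits. This leaves $2^s$ entries of $A$ and $2^s$
entries of $A'$. Sort them together, with entries of $A$ first in ties, and split the
list into $2^{3ct}$ equal runs. Replace the comparison by
$\sum_a[\mathrm{run}(A)=a]\,[\mathrm{run}(A')>a]$, adding $a$ to $z$. This is wrong only
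for pairs of entries in the same run, which form at most a $2^{-3ct}$ fraction of all
pairs. So only $O(2^{|B|})$ tuples $(u,x,y,z)$ are affected. We list them from the runs
and correct their contributions one by one.
\end{proof}

Simple functions remain simple when we multiply two of them, or sum over $2^{O(t)}$ values
of an argument. The same holds when we fix $O(t)$ positions, turn them into auxiliary
arguments or vice versa, or permute them in a way that depends on $O(t)$ other bits. Each
operation changes $c$ to another constant and lowers $H$ by $O(t)$, by amounts independent
of $H$. We will apply only constantly many such operations. So we just say \emph{simple}
when $c$ is a constant and $H/t$ exceeds a sufficiently large constant. The constant
$\eta>0$ may then be taken as small as we like.

\paragraph{Width and gain.}
Say that $G(u)$ has \emph{width $w$ on $Z$}, where $w,|Z|=O(t)$, if
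\[ G(u)=\sum_{y\in\{0,1\}^w}\phi(u,y)\,U(u,y) \]
for a simple $\phi$ and a table $U$ that ignores $Z$. We call $|Z|-w$ the \emph{gain}.
Multiplying $G$ by a simple function preserves its width. If $G_1,G_2$ have widths
$w_1,w_2$ on $Z_1,Z_2$, then $G_1G_2$ has width $w_1+w_2$ on $Z_1\cap Z_2$.

\begin{lemma}\label{lem:gain}
{\rm(a)} If $G_1$ and $G_2$ have gain at least $b$, then $\sum_uG_1(u)G_2(u)$ can be
computed in $\OO(2^{|B|-b+\eta t})$ time.

{\rm(b)} Let $G$ have gain at least $b$, and let $K\subseteq B$ have size $b$. Suppose that
the permutations $\pi_\kappa$, for $\kappa\in\{0,1\}^K$, act on a common set of $O(t)$
positions outside $K$. Then $\widehat G(u):=\sum_\kappa G(\kappa,\pi_\kappa u)$ can be
tabulated in $\OO(2^{|B|-b+\eta t})$ time.
\end{lemma}
\begin{proof}
(a) Let $W=Z_1\cup Z_2$. Once the bits outside $W$ are fixed, each of the two tables is a
vector of length at most $2^{|W|-b}$. The sum over the bits in $W$ is a bilinear form in
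these vectors, with simple coefficients. Apply Lemma~\ref{lem:lin} on $B\setminus W$ to the
first vector, and take inner products with the second.

(b) Let $W$ consist of $Z$, $K$, and the permuted positions. Once the bits outside $W$ are
fixed, both $U$ and $\widehat G$ are vectors of length at most $2^{|W|-b}$. The second is a
linear image of the first, with simple coefficients, so Lemma~\ref{lem:lin} applies.
\end{proof}

\paragraph{Layered functions.}
Fix $d\ge3$. A function $F(u)$ is \emph{$(c,T,\lambda,H)$-layered} if it comes with sets
$Z(0)\subset\cdots\subset Z(T)\subseteq B$, where $|Z(t)|=(d-1)t$, and with representations
\begin{equation}\label{eq:layer}
F(u)=\sum_{y\in\{0,1\}^{t+\lambda}}\phi(u,y)U(u,y),\qquad
U(u,y)=\sum_{y'\in\{0,1\}^{t'-t+\lambda}}\phi'(u,y,y')U'(u,y,y')
\end{equation}
for all $\lambda\le t\le t'\le T$. Here $U$ and $U'$ are tables that ignore $Z(t)$ and
$Z(t')$ respectively, and $\phi,\phi'$ are $(c,t',H)$-simple. All four may depend on $t$
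and $t'$. In particular, $F$ has width $t+\lambda$ on $Z(t)$. The second identity will be
needed only for $d=3$.

\begin{theorem}\label{thm:sum}
For all constants $d\ge3$, $1\le k\le d$, and $c$, there are constants $\eps\in(0,1)$ and
$C\ge1$ with the following property. Let $1\le\lambda\le\eps T$ and $|B|\ge H\ge CT$. Let
$F_1,\ldots,F_k$ be $(c,T,\lambda,H)$-layered, and let $\psi$ be a product of at most $c$
tables that each ignore $H$ positions. Then $\sum_u\psi(u)F_1(u)\cdots F_k(u)$ can be
computed in $\OO(2^{|B|-\eps T})$ time.
\end{theorem}

The rest of this section proves the theorem by induction on $k$. For $k=1$, the function
$\psi F_1$ has gain at least $T-\lambda$, and so does the constant function 1. Apply
Lemma~\ref{lem:gain}(a).

For $k\ge2$, let $\eps',C'$ be the constants for $k-1$ and $c+1$. Put
\[ t=T/2,\qquad \delta=10^{-5}/d,\qquad \theta=\eps'/(2C'),\qquad R=\lceil3d^2/\delta\rceil,
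\qquad b_j=(\theta/4)^{R-j}\,\frac{\delta t}{20d^2}. \]
We then choose $\eta$ and $\eps$ sufficiently small, and finally $C$ sufficiently large.
Let $Z_i(\cdot)$ be the sets belonging to $F_i$, and abbreviate $Z_i=Z_i(t)$.

\paragraph{Aligning the layers.}
We first reduce to instances in which $|Z_1\setminus Z_i|\le2\delta t$ for every $i$. The
reduction proceeds in rounds. It never moves the \emph{core} $\bigcup_iZ_i(\delta t/d^2)$,
which has at most $\delta t$ positions.

Consider an instance in round $j$ with $|Z_1\setminus Z_i|=|Z_i\setminus Z_1|>2\delta t$.
Pair $\delta t$ positions of $Z_1\setminus Z_i$ with $\delta t$ positions of
$Z_i\setminus Z_1$, all outside the core. Choose a set $K$ of $b=b_j$ positions outside
$Z_1(T)\cup\cdots\cup Z_k(T)$. For $\kappa\in\{0,1\}^K$, let $\pi_\kappa$ swap the pairs
selected by the binary codeword of $\kappa$. Set $G=\psi\prod_{l\ne i}F_l$, and define
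$\widehat F_i$ as in Lemma~\ref{lem:gain}(b). Permuting positions does not change a sum
over all $u$, so the desired sum equals
\begin{equation}\label{eq:align}
\sum_{\kappa,u}\widehat F_i(u)\,G(\kappa,\pi_\kappa u)\ -\
\sum_{\kappa\ne\kappa'}\ \sum_uF_i(\kappa',\pi_{\kappa'}\pi_\kappa u)\,G(\kappa,u).
\end{equation}

We evaluate the first term at once. The function $F_i$ has gain at least $t-\lambda\ge b$,
so we can tabulate $\widehat F_i$ in $\OO(2^{|B|-b/2})$ time. Viewed as a table on $B$, it
ignores the $b$ positions of $K$, and we make it one more factor of $\psi$. Since the core
is not moved, the $k-1$ functions $F_l(\kappa,\pi_\kappa u)$ with $l\ne i$ are
$(c,b/C',\lambda,b)$-layered. For small $\eps$ we have $\lambda\le\eps'b/C'$, so the
induction hypothesis applies with $b/C'$ in place of $T$. In all, the first term takes
$\OO(2^{|B|-\theta b})$ time.

The second term consists of fewer than $4^b$ instances of the original kind, with $b$ fewer
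positions and with $H$ lowered by at most $b$. We pass them to round $j+1$. In each of them,
$\pi_{\kappa'}\pi_\kappa$ swaps at least $\delta t/3$ pairs, and it acts on $F_i$ alone.
Hence $\sum_l|Z_1\setminus Z_l|$ drops by at least $\delta t/3$. This quantity starts below
$d^2t$, so $R$ rounds suffice.

Let $s_j=b_1+\cdots+b_{j-1}$, and note that $s_j\le\theta b_j/2$. In terms of the original
$B$, round $j$ has at most $4^{s_j}$ instances with $|B|-s_j$ positions each. Their first
terms cost
\[ \OO(2^{|B|+s_j-\theta b_j})\ \le\ \OO(2^{|B|-\theta b_1/2}) \]
in total, and $b_1=\Omega(T)$. Moreover, $s_{R+1}\le\delta t$. It therefore remains to solve
an aligned instance, whose position set we again call $B$, in $\OO(2^{|B|-2\delta t})$ time.
In such an instance,
\[ Z:=Z_1\cap\cdots\cap Z_k\quad\mbox{has size at least}\quad(d-1)t-2d\delta t. \]

\paragraph{Finishing when $(d,k)\ne(3,3)$.}
Here $\lceil k/2\rceil\le d-2$. Split the $F_i$ into two groups of at most $d-2$ functions,
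and attach $\psi$ to one group. The product of each group has width at most
$(d-2)(t+\lambda)$ on $Z$, and so has gain at least $t/2$. Lemma~\ref{lem:gain}(a) completes
this case.

\paragraph{Finishing when $d=k=3$.}
Now a product of two factors has no gain, and we need one more step. Let $\tau=t/128$. Write
$F_i=\sum_{y_i}\phi_iU_i$ as in (\ref{eq:layer}), with $t'=t+\tau$. All three tables $U_i$
ignore $Z$. Regard the bits of $y_1$ and $y_2$ as new sets of positions $Y_1$ and $Y_2$, each
of size $t+\lambda$, and let
\[ B^*=(B\setminus Z)\cup Y_1\cup Y_2,\qquad\mbox{so that}\qquad
|B^*|\le|B|+6\delta t+2\lambda. \]
The desired sum is the sum of $G_1G_2G_3$ over $\{0,1\}^{B^*}$, where
\[ G_1=U_1,\qquad G_2=U_2,\qquad
G_3=\sum_{y_3}\Big(\sum_{\mbox{\scriptsize bits in }Z}\psi\phi_1\phi_2\phi_3\Big)U_3. \]
Let $J=Z_1(t+\tau)\setminus Z_1(t)$, which has size $2\tau$. Then
\begin{itemize}
\item $G_1$ has width $\tau+\lambda$ on $J\cup Y_2$, by the second identity in (\ref{eq:layer});
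\item $G_2$ has width 0 on $Y_1$;
\item $G_3$ has width $t+\lambda$ on $Y_1\cup Y_2$.
\end{itemize}
Each of the three has gain at least $t$.

Reserve 64 positions of $Y_1$ for each position of $J$, disjointly. Choose a set $K$ of
$b=\tau/10$ positions outside $J\cup Y_1\cup Y_2$. For $\kappa\in\{0,1\}^K$, let $\pi_\kappa$
swap each position of $J$ with one of its reserved positions, as selected by the 64-ary
codeword of $\kappa$. For $\kappa\ne\kappa'$, the distance of the code gives
\begin{equation}\label{eq:overlap}
|\pi_\kappa(J)\cap\pi_{\kappa'}(Y_1)|\ \ge\ |\pi_\kappa(J)\setminus\pi_{\kappa'}(J)|\ \ge\ 3\tau/2.
\end{equation}
Writing $G_i^\kappa(u)=G_i(\kappa,\pi_\kappa u)$, the desired sum equals
\[ \sum_u\widehat G_1\widehat G_2\widehat G_3\ -
\sum_{\kappa_1,\kappa_2,\kappa_3\ \mbox{\scriptsize not all equal}}\ \
\sum_uG_1^{\kappa_1}G_2^{\kappa_2}G_3^{\kappa_3}. \]
The first term takes $\OO(2^{|B^*|-b+\eta t})$ time by Lemma~\ref{lem:gain}(b). For a cross
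term, there are two cases, and both use (\ref{eq:overlap}).
\begin{itemize}
\item If $\kappa_1\ne\kappa_2$, then $G_1^{\kappa_1}G_2^{\kappa_2}$ has width $\tau+\lambda$ on
a set of at least $3\tau/2$ positions.
\item Otherwise $\kappa_1\ne\kappa_3$. Then $G_1^{\kappa_1}G_3^{\kappa_3}$ has width
$t+\tau+2\lambda$ on a set of at least $|Y_2|+3\tau/2$ positions.
\end{itemize}
Either way, two of the factors have a product with gain at least $\tau/2-\lambda$. Apply
Lemma~\ref{lem:gain}(a) to this product and the third factor. All cross terms together take
$\OO(2^{3b}\cdot2^{|B^*|-b-\tau/2+\lambda+\eta t})$ time. The total is thus
$\OO(2^{|B^*|-t/1280+\eta t})$, which is within $\OO(2^{|B|-2\delta t})$. This proves
Theorem~\ref{thm:sum}.\hfill$\Box$

\section{Algorithm for Klee's Measure Problem}\label{sec:klee}

We compute the volume of the part of a bounding box that is \emph{not} covered. Sort the box
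coordinates along each axis, and number the intervals between them. Allowing intervals of
length zero, we may assume the following. Each axis is $\{0,\ldots,N_0-1\}$, for a power of two
$N_0=\Theta(N)$. A point $x$ has weight $\prod_iw_i(x_i)$. Each side of a box is a range of
integers, whose two \emph{ends} lie in gaps between integers. No two ends share a gap.

A box \emph{cuts} a box-shaped cell along axis $i$ if it meets the cell and has an $i$-end
strictly inside the cell's $i$-th range. It is \emph{short} if it cuts the cell along at least
two axes. As in \cite{OY,Chan13}, only short boxes need to be stored. A cell contained in a box
contributes nothing, and a box that cuts only along axis $i$ is accounted for by setting $w_i$
to zero on a range. We keep each $w_i$ in a persistent balanced tree, which supports zeroing and
summing a range in $O(\log N)$ time. A cell with $s$ short boxes can then be split in two, or
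rewritten as an independent instance of size $O(s+1)$, in $\OO(s+1)$ time.

We use a standard type of partition (see \cite{OY,Chan10}).

\begin{lemma}\label{lem:cut}
For each set $I$ of at least two axes, let $N_I$ be the number of boxes that cut a given cell
along all axes in $I$. Let $\rho_1,\ldots,\rho_d$ be positive integers. We can divide the cell
into $O(\prod_i\rho_i)$ subcells such that, for every $I$, each subcell is cut along all axes in
$I$ by at most $N_I/\prod_{i\in I}\rho_i$ boxes. This takes
$\OO\big((1+\sum_{i<j}N_{\{i,j\}}/(\rho_i\rho_j))\prod_i\rho_i\big)$ time.
\end{lemma}
\begin{proof}
For $i=1,\ldots,d$, split every current cell along axis $i$. For each $I\ni i$, if $s$ boxes cut
the cell along all axes in $I$, split at every $\lceil s/\rho_i\rceil$-th $i$-end of these boxes.
This makes $O(\rho_i)$ parts and divides the count for $I$ by at least $\rho_i$. Carry out the
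splits in balanced binary order. At any of the logarithmically many levels, a box cuts
$O(\prod_{l\ne i,j}\rho_l)$ cells along both $i$ and $j$, which gives the time bound.
\end{proof}

\paragraph{Reducing to rectangles.}
Apply Lemma~\ref{lem:cut} with all $\rho_i=\lceil2N^{1/3}\rceil$. In $\OO(N^{(d+1)/3})$ time we
get $O(N^{d/3})$ instances of size $O(N^{1/3})$, in which no box cuts along three axes. Since
$(d+1)/3<d/2$, it suffices to beat the exponent $d/2$ on such instances. So from now on, every
box is an \emph{$(i,j)$-rectangle}: it restricts two coordinates $i,j$ and no others.

\paragraph{Defining the grid.}
Let $\eps,C$ be the constants of Theorem~\ref{thm:sum}, for $k=d$ and for a constant $c$ that
depends only on $d$ and is determined below. Put
\[ T=\alpha\log N,\qquad g=N^\beta,\qquad h=g^{2d+4},\qquad\lambda=2\log h,\qquad
r=2^L=\Theta(\sqrt N/g). \]
We first choose the constant $\alpha>0$ small, and then $\beta>0$ much smaller, so that $CT\le L$
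and $h^{d^2}\le2^{\eps T/2}$. In particular, $\lambda\le\eps T$.

Divide each axis into $r$ equal \emph{slabs}. A grid cell is a tuple $u=(u_1,\ldots,u_d)$ of slab
numbers, which we view as a string of $dL$ bits. The \emph{$t$-block} of $u_j$ is the union of the
$2^t$ slabs whose numbers agree with $u_j$ except in the last $t$ bits. For $i\ne j$, consider the
$(i,j)$-rectangles that have a $j$-end strictly inside the $t$-block of $u_j$. Let $E_{ij}^t(u)$
be the set of their $i$-ends that lie strictly inside slab $u_i$. These sets grow with $t$.

Call the pair $(u_i,u_j)$ \emph{heavy} if $|E_{ij}^t(u)|$ or $|E_{ji}^t(u)|$ exceeds $h2^t$ for
some $t\le T$, and \emph{light} otherwise. For fixed $t$, each rectangle contributes $O(1)$ ends
over all slab--block combinations. So $O(N/(h2^t))$ combinations exceed the threshold, and each
accounts for $2^t$ pairs. Hence there are $\OO(N/h)$ heavy pairs.

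\paragraph{Handling heavy pairs.}

\begin{lemma}\label{lem:heavy}
The total uncovered weight of the grid cells that have a heavy pair can be computed in
$\OO(Nr^{d-2})$ time.
\end{lemma}
\begin{proof}
Treat the pairs of axes one after another. To avoid double counting, cover the heavy pairs already
treated by $O(N)$ temporary rectangles. Their ends lie on slab boundaries.

Consider axes 1 and 2. Bisect repeatedly along these axes to obtain the $r^2$ \emph{columns} given
by $(u_1,u_2)$. At each level, a rectangle is short in $O(1)$, $O(r)$, or $O(r^2)$ cells, according
to whether it involves two, one, or none of these axes. The last case requires $d\ge4$, so this
takes $\OO(Nr^{d-2})$ time.

In a column, $N_{\{1,l\}}$ and $N_{\{2,l\}}$ are at most $N_0/r$ for all $l\ge3$. Apply
Lemma~\ref{lem:cut} to each heavy column, with $\rho_1=\rho_2=\lceil2N_0/r^2\rceil=\Theta(g^2)$ and
$\rho_l=r$ for $l\ge3$. In each subcell, no short rectangle involves exactly one of the axes 1 and
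2. The uncovered weight is therefore a product of two numbers. One comes from a planar instance with
$O(N_{\{1,2\}}/g^4)$ rectangles, which a plane sweep solves in near-linear time. The other comes from
an instance with $O(N/r^2)=O(g^2)$ rectangles in $d-2$ dimensions, which brute force solves in
$O(g^{2d})$ time. The column thus costs $\OO(r^{d-2}(N_{\{1,2\}}+h))$. There are $\OO(N/h)$ heavy
columns, and their values $N_{\{1,2\}}$ sum to $O(N)$.
\end{proof}

\paragraph{Writing the rest as a sum of products.}
Let $x$ be a point in a cell $u$ whose pairs are all light. Let $\sigma_{ij}\in\{0,\ldots,h\}$ count
the ends in $E_{ij}^0(u)$ below $x_i$. We handle each of the $O(h^{d^2})$ possible vectors
$\sigma=(\sigma_{ij})$ separately. Fix one of them.

Whether $x$ lies in an $(i,j)$-rectangle that contains the cell, or in one that cuts it along both
axes, is determined by $u_i,u_j,\sigma_{ij},\sigma_{ji}$. Let $\psi_{ij}(u)$ be 0 if it does, and 1
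otherwise. Put $\psi=\prod_{i<j}\psi_{ij}$. Since $d\ge3$, any table that depends on $u$ only through
$(u_i,u_j)$ ignores $L$ positions.

The remaining rectangles cut the cell along one axis. For $\xi$ in slab $u_i$, define $w_i^t(u,\xi)$
to be 0 if, for some $j$, there is an $(i,j)$-rectangle that
\begin{itemize}
\item has an $i$-end strictly inside slab $u_i$,
\item has an $i$-side that contains $\xi$, and
\item has a $j$-side that contains the $t$-block of $u_j$.
\end{itemize}
Otherwise let $w_i^t(u,\xi)=w_i(\xi)$. Define
\[ F_i(u)=\sum_{\xi\mbox{\scriptsize\ in slab }u_i}w_i^0(u,\xi)\prod_{j\ne i}
\big[(u_i,u_j)\mbox{ is light, and exactly $\sigma_{ij}$ ends in $E^0_{ij}(u)$ are below }\xi\big]. \]
The uncovered weight that we want, for this $\sigma$, is exactly $\sum_u\psi(u)F_1(u)\cdots F_d(u)$.

The vector $w_i^t(u,\cdot)$ depends only on $u_i$ and the $t$-blocks of the other $u_j$. For $t\le t'$,
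it arises from $w_i^{t'}(u,\cdot)$ by zeroing the $i$-sides of rectangles that span the $t$-block but not
the $t'$-block. Such a rectangle has a $j$-end strictly inside the $t'$-block, so its $i$-ends inside slab
$u_i$ belong to $E_{ij}^{t'}(u)$. We can therefore build persistent trees for all these vectors, for
$t=L,\ldots,0$ in turn, in $\OO(r^d+Nr^{d-2})=\OO(Nr^{d-2})$ time. This is done only once, since the trees
do not depend on $\sigma$.

\begin{lemma}\label{lem:layer}
After $N2^{O(T)}$ further preprocessing time, $F_i$ is $(c,T,\lambda,L)$-layered, where $Z(t)$ consists of
the last $t$ bits of each $u_j$ with $j\ne i$. The constant $c$ and the constant in the exponent depend
only on $d$.
\end{lemma}
\begin{proof}
Fix $\lambda\le t\le t'\le T$. Put $\tau=t'-t$, $E_j=E_{ij}^t(u)$, and $E_j'=E_{ij}^{t'}(u)$. By the
preceding paragraph,
\begin{equation}\label{eq:step}
F_i(u)=\sum_\xi w_i^t(u,\xi)\prod_{j\ne i}e_j(\xi),\qquad
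w_i^t(u,\xi)=w_i^{t'}(u,\xi)\prod_{j\ne i}e_j'(\xi).
\end{equation}
Here $e_j$ and $e'_j$ are 0--1 step functions determined by $(u_i,u_j)$, and they jump only at ends in $E_j$
and $E'_j$ respectively. We will group the $\xi$ into intervals on which these functions are constant, and
give the intervals short names.

\smallskip\noindent\emph{Intervals.}
Consider the dyadic subintervals of slab $u_i$. An interval \emph{holds} the ends strictly inside it. For each
$j\ne i$, form three sorted lists:
\begin{itemize}
\item $\PP_j$, the maximal intervals that hold no end of $E_j$ and at most $2^\tau$ ends of $E'_j$;
\item $\AAA_j$, the maximal intervals that hold no end of $E'_j$;
\item $\QQ_j$, the pairs $(v,a)$ where $a\in\AAA_j$ and $v\supseteq a$ is a dyadic interval that holds at most
$2^\tau$ ends of $E'_j$.
\end{itemize}
If $|E'_j|>h2^{t'}$, make all three lists empty instead. If $|E_j|>h2^t$, make $\PP_j$ empty. In both cases
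$F_i(u)=0$. Note that $\PP_j$ ignores $Z(t)$, while $\AAA_j$ and $\QQ_j$ ignore $Z(t')$. Counting level by level
in the dyadic tree gives
\[ |\PP_j|=O(h2^t\log N),\qquad|\AAA_j|=O(h2^{t'}\log N),\qquad|\QQ_j|=O(h2^{t'}\log^2N). \]
It also shows that each $v$ occurs in $O(2^\tau\log N)$ pairs of $\QQ_j$.

Call the members of the common refinement of the $\PP_j$ \emph{pieces}, and those of the common refinement of the
$\AAA_j$ \emph{atoms}. If some $\PP_j$ is empty, there are no pieces. Dyadic intervals are nested or disjoint, so
every piece belongs to some $\PP_j$, and every atom to some $\AAA_j$. Every piece $v$ is a union of atoms. If such
an atom $a$ belongs to $\AAA_j$, then $(v,a)\in\QQ_j$.

\smallskip\noindent\emph{Names.}
Give each dyadic interval $v$ an independent random hash value $\mu(v)\in\{0,1\}^t$. By the Chernoff bound, the
following holds with high probability, for all lists at once. Each value is taken by $O(h\log N)$ members of
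$\PP_j$, and by the first components of $O(h2^\tau\log^2N)$ pairs of $\QQ_j$. The method of conditional
expectations~\cite{Rag} finds such a $\mu$ deterministically in $N2^{O(T)}$ time.

Name a piece $v$ by $y=(\mu(v),j,s)$. Here $j$ is least with $v\in\PP_j$, and $s$ is the rank of $v$ among the
members of $\PP_j$ with that hash value. Name an atom $a\subseteq v$ by $y'=(j',s')$. Here $j'$ is least with
$a\in\AAA_{j'}$, and $s'$ is the rank of $(v,a)$ among the pairs of $\QQ_{j'}$ with hash value $\mu(v)$. Since
$2^\lambda=h^2$, these names fit in $t+\lambda$ and $\tau+\lambda$ bits for large $N$.

\smallskip\noindent\emph{The representation.}
If $y$ names a piece $v$, let $U(u,y)=\sum_{\xi\in v}w_i^t(u,\xi)$, and let $\phi(u,y)$ be the value of
$\prod_je_j$ on $v$. If moreover $y'$ names an atom $a\subseteq v$, let $\phi'(u,y,y')$ be the value of
$\prod_je'_j$ on $a$. To define $U'(u,y,y')$, use only $y'$ and the hash value in $y$ to look up a pair $(v',a)$
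in $\QQ_{j'}$, and take $\sum_{\xi\in a}w_i^{t'}(u,\xi)$. All undefined entries are 0.

Now (\ref{eq:layer}) follows from (\ref{eq:step}). By construction, $U$ ignores $Z(t)$ and $U'$ ignores $Z(t')$.
An entry of either needs $O(1)$ list searches and one range sum, so both are tables.

It remains to check that $\phi'$ is simple; $\phi$ is treated in the same way. The arguments $y,y'$ address an
interval $v\in\PP_j$ and a pair $(v',a)\in\QQ_{j'}$. Let $z$ guess, for each $l\ne i$, the index of the member of
$\PP_l$ that contains $v$ and the index of the member of $\AAA_l$ that contains $a$. There are
$2^{O(t'+\lambda)}=2^{O(t')}$ guesses, and at most one is correct. A correct guess exists iff $v$ is a piece and
$a$ is an atom. The containments, the minimality of $j$ and $j'$, and the equality $v=v'$ are verified by $O(1)$
comparisons of integer endpoints and lengths. Each number compared is read from a table that depends on $u$ only
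through one pair $(u_i,u_l)$. (We use separate comparisons for each possible $j$ and $j'$, and make them trivially
true when $y,y'$ specify other values.) Given $z$, the value of $e'_l$ on $a$ and the existence of the addressed list
entries are read from such tables as well. Thus $\phi'$ is $(c,t',L)$-simple.

Finally, there are $O(r^2)=O(N)$ pairs $(u_i,u_l)$. With orthogonal range searching to find the relevant rectangles,
their lists and tables, including $\psi_{il}$, take $2^{O(T)}$ time per pair.
\end{proof}

\paragraph{Putting it together.}
Use Lemma~\ref{lem:heavy} once, and Theorem~\ref{thm:sum} once for each $\sigma$. The total time is
\[ \OO\big(Nr^{d-2}+h^{d^2}(N2^{O(T)}+r^d2^{-\eps T})\big)\ =\
\OO\big(N^{d/2-\beta}+N^{1+O(\alpha)}+N^{d/2-\eps\alpha/2}\big). \]
For small $\alpha$, all three exponents are below $d/2$. We have proved:

\begin{theorem}\label{thm:klee}
For every constant $d\ge3$ there is an $\eps>0$ such that Problem~\ref{p:klee} can be solved deterministically in
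$O(N^{d/2-\eps})$ time.
\end{theorem}

\section{Algorithms for the Hausdorff Problem}\label{sec:haus}

To test emptiness in Problem~\ref{p:col}, replace all coordinates by their ranks. Then push the facets of the
orthants and of $\Gamma$ outward by distinct amounts in $(0,1/2)$. Rounding to the nearest integer point shows that an
empty intersection stays empty, while a nonempty one acquires positive volume. So emptiness reduces to volume, and we
may assume that all facet coordinates are distinct.

\paragraph{Many colors.}
For $d=3$, the complement of a union of $s$ orthants can be decomposed into $O(s)$ boxes in $\OO(s)$ time
(see \cite{CDEK} and \cite[Section~1]{Chan23}). So Theorem~\ref{thm:klee} applies directly to Problem~\ref{p:col}.

For $d\ge4$, suppose that each color has at most $m\le N$ orthants. We run the recursion of
\cite[Section~2]{Chan23} and stop it early. We use the following properties, which come from the algorithm and its
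analysis there.
\begin{itemize}
\item A node consists of a cell, a subset of the colored orthants, and a set of extra boxes to be avoided. Coordinates may
have been changed by nondecreasing maps.
\item A node is split into two children by a hyperplane, in near-linear time. The axes are used in cyclic order, and the
answer at a node is the sum of the answers at its children.
\item A node at depth $\ell$ has $\OO(N/2^{2\ell/d})$ objects. A node with $s$ objects can be solved in $\OO(s^{d/2})$ time.
\end{itemize}
Let $M=(N/m)^{1/3}$, and stop at a depth $\ell$ with $2^{2\ell/d}=\Theta(N/M)$. Reaching this depth takes
$\OO(2^\ell M)$ time.

Call a node \emph{bad} if there are four distinct axes and two orthants of the same color, possibly equal, such that one
cuts the cell along the first two axes and the other cuts it along the last two. There are $O(Nm)$ possible witnesses.
When a cell is split along one of its four axes, a witness survives in at most one child. So at depth $\ell$ there are
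$O(Nm\cdot2^{\ell-4\ell/d})=O(2^\ell/M)$ bad nodes. We solve each in $\OO(M^{d/2})$ time.

At any other node, fix a color $\chi$ with $s$ orthants. Join two axes by an edge if some orthant of this color cuts the cell
along both. This graph has no two disjoint edges, so its edges form a triangle or a star. We claim that the part of the cell
outside $S_\chi$ decomposes into $O(s)$ boxes in $\OO(s)$ time. The orthants that are not short leave a single box, possibly
empty, and we clip to it. For a triangle, the short orthants involve only three coordinates, and we use the three-dimensional
decomposition. For a star with center $i$, sweep along axis $i$. Between consecutive $i$-ends, each active orthant is a
halfspace, so the remainder is one box. This proves the claim.

Such a node is therefore an instance of Problem~\ref{p:klee} with $\OO(M)$ boxes. The total time is
$\OO(2^\ell(M^{d/2-1}+M^{d/2-\eps}))$, where $2^\ell=\Theta((N/M)^{d/2})$. Renaming $\eps$, we obtain:

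\begin{theorem}\label{thm:col}
For every constant $d\ge3$ there is an $\eps>0$ such that Problem~\ref{p:col}, with at most $m$ orthants per color, can be
solved deterministically in $\OO(N^{d/2-\eps}m^\eps)$ time. For $d=3$, the time is $O(N^{3/2-\eps})$ regardless of $m$.
\end{theorem}

\paragraph{Few colors.}
Add to a set of orthants the $2d$ closed halfspaces lying beyond the facets of $\Gamma$. A \emph{vertex} of the set is a point
that is interior to none of these objects and lies, for each axis $i$, on a facet orthogonal to axis $i$. Near $\Gamma$, all the
objects can be replaced by congruent hypercubes. A union of $s$ congruent hypercubes has complexity
$O(s^{\down{d/2}})$~\cite{BSTY}, so $s$ orthants have $O(s^{\down{d/2}})$ vertices. The update rule in the next proof is known for
orthants of one orientation (see, e.g., \cite{KLV}), and the analysis is the usual one for random insertions~\cite{CS}.

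\begin{lemma}\label{lem:vert}
The vertices of $s$ orthants with distinct facet coordinates can be listed in $\OO(s^{\down{d/2}})$ expected time.
\end{lemma}
\begin{proof}
Start with the corners of $\Gamma$ and insert the orthants in random order. Inserting an orthant $o$ destroys exactly the vertices
in its interior.

Let $v$ be a new vertex, and let $I\ne\emptyset$ be the set of axes for which it lies on a facet of $o$. For each $i\in I$ in turn,
slide the point along axis $i$, in the direction in which $o$ is unbounded, until it first lies on an old facet orthogonal to axis
$i$. This happens at the boundary of $\Gamma$ at the latest. Until then, the point can neither enter the interior of an old object nor
leave an old facet. So we end at an old vertex in the interior of $o$.

Hence every new vertex arises from a destroyed one by replacing some coordinates with those of the corner of $o$. Using dynamic range
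trees, we report the destroyed vertices and test the fewer than $2^d$ candidates from each, in $\OO(1)$ time per destroyed vertex. A vertex
is defined by at most $d$ orthants. So the $j$-th insertion creates $(d/j)\cdot O(j^{\down{d/2}})$ vertices in expectation. Summing over
$j$ proves the lemma.
\end{proof}

Suppose that $\Gamma\cap\bigcap_\chi S_\chi$ is nonempty, and let $x$ be its lexicographically smallest point. For each $i$, a slight
decrease of $x_i$ leaves either $\Gamma$ or some $S_{\chi_i}$. In the latter case, $x$ is interior to no orthant of color $\chi_i$, and it
lies on a facet of one that is orthogonal to axis $i$. Thus $x$ is a vertex of the orthants of at most $d$ colors. With $n$ colors, we can
therefore test emptiness by applying Lemma~\ref{lem:vert} to each of the $O(n^d)$ sets of at most $d$ colors. Each vertex is checked against
all colors in $\OO(n)$ time by range searching.

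\begin{theorem}\label{thm:haus}
For every constant $d\ge3$ there is an $\eps>0$ such that Problem~\ref{p:haus} can be solved
\begin{enumerate}
\item[\rm(a)] deterministically in $\OO(m^{d/2}n^{d/2-\eps})$ time, and in $O(n^{d-\eps})$ time when $m=n$;
\item[\rm(b)] in $\OO(n^{d+1}m^{\down{d/2}})$ expected time;
\item[\rm(c)] in $O((mn)^{d/2-\eps})$ expected time for all $m$ and $n$, if $d$ is odd.
\end{enumerate}
\end{theorem}
\begin{proof}
Use the reductions of Section~\ref{sec:intro}, discarding grid cells in which some color is absent. Each color has $O(m)$ orthants over all
cells. Summing the bound of Theorem~\ref{thm:col} over the cells gives (a). For each set of at most $d$ colors, the bounds of
Lemma~\ref{lem:vert} sum to $\OO(m^{\down{d/2}})$, which gives (b). For (c), if $n\le m^{1/(2d+4)}$, then (b) is
$\OO((mn)^{d/2}m^{-1/4})$. Otherwise $n\ge(mn)^{1/(2d+5)}$, and we use (a). Decreasing $\eps$ absorbs the logarithmic factors.
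\end{proof}

\section{Conditional Lower Bound}\label{sec:lb}

We now show that Theorem~\ref{thm:haus}(c) is unlikely to extend to even $d$. In the \emph{$k$-Orthogonal Vectors} problem, we are given $k$
lists of $s$ vectors in $\{0,1\}^D$. We must pick one vector from each list so that, in every coordinate, some chosen vector is 0. The
\emph{$k$-Orthogonal Vectors Hypothesis}, in its moderate-dimension form, says that no algorithm, even a randomized one, solves this in
$s^{k-\delta}D^{O(1)}$ time for a constant $\delta>0$. To our knowledge, this form has not been refuted. Bringmann and Nusser~\cite{BN} used
the case $k=2$ to show that $mn$ is essentially optimal for Problem~\ref{p:haus} in the plane.

We use Lemma~3.1 of \cite{Chan23}. It considers $n$ translates of shapes, where the shapes are unions of $m$ orthants in total. It reduces
testing whether the translates have a common point to Problem~\ref{p:haus} with $|P|=O(n)$ and $|Q|=O(m)$.

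Let $k=\down{d/2}$, and let $v_{l,a}$ be the $a$-th vector of list $l$. For $1\le l\le k$ and $1\le j\le D$, define the shapes
\[ X_l=\bigcup_{a=1}^s\{x:\ x_{2l-1}\le a\le x_{2l}\},\qquad
Y_j=\bigcup_{l,a:\ v_{l,a}[j]=0}\{x:\ x_{2l-1}\ge a\ge x_{2l}\}. \]
Each set in these unions becomes an orthant if we also require its other coordinates to be nonnegative.

Suppose that $x$ lies in all the shapes. For each $l$, choose $a_l$ with $x_{2l-1}\le a_l\le x_{2l}$. Then $x_{2l-1}\ge a\ge x_{2l}$ forces
$a=a_l$. So $x\in Y_j$ implies $v_{l,a_l}[j]=0$ for some $l$, and the vectors $v_{l,a_l}$ form a solution. Conversely, a solution gives the
common point with $x_{2l-1}=x_{2l}=a_l$ (and $x_d=0$ if $d$ is odd). There are $k+D$ shapes and $O(sD)$ orthants. We conclude:

\begin{theorem}
Let $d\ge4$. Under the $\down{d/2}$-Orthogonal Vectors Hypothesis, Problem~\ref{p:haus} cannot be solved in $m^{\down{d/2}-\delta}n^{O(1)}$
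time for any constant $\delta>0$. Thus the exponent of $m$ is optimal in Theorem~\ref{thm:haus}(b), and also in
Theorem~\ref{thm:haus}(a) when $d$ is even.
\end{theorem}

\section{Final Remarks}

We have shown that, in every dimension $d\ge3$, the exponent of Klee's measure problem is below $d/2$, and the exponent of the balanced
translational Hausdorff problem is below $d$. The latter also holds for the undirected distance, which reduces to the directed one on sets of
size $m+n$ (see \cite{ABGK}). By the lower bounds in \cite{Chan10,Chan23}, neither improvement is possible for combinatorial algorithms unless
the Combinatorial $k$-Clique Hypothesis fails.

We have not determined the true exponents. The nested choices of scale in Theorem~\ref{thm:sum} make $\eps$ far too small to matter in
practice, and we do not know whether the saving can be made proportional to $d$.

Chan's algorithm also finds a point of maximum or minimum depth among the regions $S_\chi$, and we have not improved that part of his theorem.
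Our method subtracts cross terms, so it does not apply directly when sums are replaced by maxima.

\end{document}
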